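\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Cutoff on random graphs with arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a configuration model with minimum degree at least $3$ and otherwise arbitrary degrees. We estimate the worst-case mixing times of simple and nonbacktracking random walk on $G$, and give a necessary and sufficient condition on the degrees for cutoff. The condition is the same for both walks, and when it holds the nonbacktracking walk is asymptotically at least as fast. For i.i.d.\ degrees distributed as $D$, both walks have cutoff at the entropic time once $\E[D\log D]<\infty$. The window is $O(\sqrt{\log n})$ if and only if $\E[D\log^2D]<\infty$, and simple random walk then has a Gaussian profile. We also prove an upper bound on the entropy of simple random walk on a Galton--Watson tree that is attained exactly by regular trees.
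\end{abstract}
\maketitle

\section{Introduction}

This paper determines when simple random walk (SRW) and the nonbacktracking random walk (NBRW) have cutoff on a random graph with prescribed degrees, and where it occurs. On random $d$-regular graphs, Lubetzky and Sly~\cite{LS} proved cutoff for both walks, with a Gaussian profile for SRW. There the NBRW is faster by a factor of $d/(d-2)$, in the spirit of the spectral comparison in~\cite{ABLS}. For irregular configuration models, the known results bound the maximum degree, and for SRW they do not identify the shape of the transition. We remove the bound and find the shape.

For a Markov chain with kernel $P$ and stationary law $\pi$, write
\[
d^{(x)}_\tv(t)=\|P^t(x,\cdot)-\pi\|_\tv,\qquad d_\tv(t)=\max_x d^{(x)}_\tv(t),
\]
and $\tmix(\epsilon)=\min\{t:d_\tv(t)\le\epsilon\}$. A sequence of chains on random graphs has \emph{cutoff} if $\tmix(\epsilon)/\tmix(1-\epsilon)\to1$ in probability for each $0<\epsilon<1$. The \emph{window} is $O(w)$ if $(\tmix(\epsilon)-\tmix(1-\epsilon))/w$ is tight for each $\epsilon$. The NBRW is a chain on directed edges.

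Two effects govern mixing from the worst start. First, the walk has to leave the slowest neighborhood that occurs in the graph. Second, it has to accumulate, in a typical environment, enough entropy to fill the graph. With bounded degrees the first effect is negligible and the second is concentrated. With hubs, the first may dominate, and the second may be driven by a few large jumps.

Let $(d_v)_{v\in V}$ be integers with $d_v\ge3$ and even sum $N$. Let $G$ be the multigraph obtained by matching the $N$ half-edges uniformly at random. Asymptotic statements refer to a sequence of such degree sequences with $N\to\infty$, and w.h.p.\ means with probability tending to $1$. Let $Z+1$ be the degree of the vertex of a uniformly chosen half-edge, and put
\[
\mu=\E\log Z,\qquad \mu_2=\E\log^2Z .
\]
Let $(T,\rho)$ be the augmented Galton--Watson (GW) tree, in which the root has $Z+1$ children and the other vertices have $Z$ children, independently. With $H$ denoting Shannon entropy and $(X_t)$ denoting SRW on $T$, the asymptotic entropies of SRW and NBRW are
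\begin{equation}\label{eq:h}
\bh_X=\lim_{t\to\infty}\frac1t\,\E\,H\big(\P_\rho(X_t\in\cdot\mid T)\big),\qquad \bh_Y=\mu .
\end{equation}

Consider first $n$ vertices with i.i.d.\ degrees. Berestycki, Lubetzky, Peres and Sly~\cite{BLPS} proved cutoff for SRW at $\bh_X^{-1}\log n$ from a typical vertex. Ben-Hamou, Lubetzky and Peres~\cite{BLP} proved it from the worst vertex, with window $O(\sqrt{\log n})$, and showed that $\bh_X<\bh_Y$. They assume minimum degree $3$, $\E Z<\infty$, and $\P(Z>\exp[(\log n)^{1/2-\delta}])=o(1/n)$, which excludes all power laws. For the NBRW, worst-case cutoff is due to~\cite{BS,BLPS}. Ben-Hamou and Salez~\cite{BS} also found its Gaussian profile, for maximum degree $N^{o(1)}$ and under moment conditions on $\log Z$. Later work covers bounded-degree graphs with communities~\cite{HSS}. Recently Sly and Yang~\cite{SY} proved worst-case cutoff for SRW on preferential attachment graphs with degree exponent at least $3$, which have hubs of polynomial degree; they leave the profile open.

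To describe the slowest neighborhood, set $m_0=1$ and
\begin{equation}\label{eq:trap}
k_j=\min\big\{k:\P(Z\le k)^{m_j}\ge 1/N\big\},\qquad m_{j+1}=m_jk_j .
\end{equation}
Thus $k_j$ is the smallest offspring bound that $m_j$ vertices obey simultaneously with probability at least $1/N$. The sequence $(k_j)$ is nondecreasing. Let
\[
J=\max\{j:m_j\le\log N\},\qquad r_X=\Big\lfloor\sum_{j<J}\frac{k_j+1}{k_j-1}\Big\rfloor,\qquad r_Y=J .
\]
Note that $J\le r_X\le3J\le 3\log_2\log N$. Write $(\bh,r)$ for $(\bh_X,r_X)$ or $(\bh_Y,r_Y)$, according to the walk, and put
\[
t_\star=\frac{\log N}{\bh},\qquad w=\sqrt{\frac{\mu_2\log N}{\mu^3}} .
\]

\begin{maintheorem}\label{thm:general}
Consider SRW or NBRW on $G$, for any degree sequences with minimum degree at least $3$. If $t_\star+r$ is bounded, then $\tmix(\epsilon)$ is tight. Suppose that $t_\star+r\to\infty$. Then for each $0<\epsilon<1$ there is $C(\epsilon)$ such that w.h.p.\ $\tmix(\epsilon)\asymp t_\star+r$ and
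\begin{equation}\label{eq:location}
|\tmix(\epsilon)-t_\star-r|\le C(\epsilon)\,(w+r^{2/3}) .
\end{equation}
The walk has cutoff if and only if
\begin{equation}\label{eq:criterion}
\min\Big\{\frac{\mu_2}{\mu\log N},\ \frac{\log N}{\mu J}\Big\}\longrightarrow0 .
\end{equation}
In that case both walks have cutoff, each at its own time $t_\star+r$, and this time is no larger for the NBRW than for SRW.
\end{maintheorem}

For example, let a fraction $\alpha\le\frac12$ of the half-edges belong to vertices of degree about $N^{1/10}$, and the rest to vertices of degree $3$. There is cutoff if $\alpha\ll1/\log N$ or $\alpha\gg1/\log\log N$, and there is none in between. In the second regime the cutoff is caused by the slowest neighborhood alone. It occurs at $3\log_2\log N$ for SRW and at $\log_2\log N$ for the NBRW.

In the next theorem the degrees are i.i.d.\ with law $(p_k)$, conditioned to have an even sum, and $Z$, $\bh_X$, $\bh_Y$ refer to the limiting law $\P(Z=k-1)\propto kp_k$.

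\begin{maintheorem}\label{thm:iid}
Let $G$ have $n$ vertices and degree distribution $(p_k)_{k\ge3}$ with $\sum_k p_k\,k\log k<\infty$. Then SRW and NBRW have worst-case cutoff at $\bh_X^{-1}\log n$ and $\bh_Y^{-1}\log n$ respectively, and $\bh_X<\bh_Y$. For either walk, the window is $O(\sqrt{\log n})$ if and only if $\sum_kp_k\,k\log^2k<\infty$. In that case, unless the walk is the NBRW and $Z$ is constant, there is $\sigma>0$ such that for every $y\in\mathbb R$,
\[
d_\tv\Big(\bh^{-1}\log n+y\,\sigma\,\bh^{-3/2}\sqrt{\log n}\Big)\longrightarrow\frac1{\sqrt{2\pi}}\int_y^\infty e^{-u^2/2}\,du\quad\text{in probability.}
\]
\end{maintheorem}

This covers every power law with exponent greater than $2$. The first moment condition is also sharp: if $\sum kp_k<\infty=\sum p_k\,k\log k$, then $\tmix(\epsilon)=o(\log n)$ by Theorem~\ref{thm:general}. As noted in~\cite{BLP}, vertices of degree $1$ or $2$ typically destroy worst-case cutoff for SRW. Our results pass to uniform simple graphs when $\sum d_v^2=O(N)$, by~\cite{Janson}; we do not treat simple graphs beyond that range.

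The comparison of the two walks rests on the following inequality. It sharpens~\cite[Proposition~1.2]{BLP}, which gives $\bh_X<\bh_Y$ when $Z\ge2$ and $\E Z<\infty$.

\begin{proposition}\label{prop:entropy}
Let $Z\ge1$ satisfy $0<\E\log Z<\infty$. Then
\[
\bh_X\le\E\Big[\frac{Z-1}{Z+1}\log Z\Big]<\bh_Y ,
\]
with equality on the left if and only if $Z$ is constant.
\end{proposition}

For $\E Z<\infty$, the results of Lin~\cite{Lin} and~\cite{LPP} give the complementary bound $\bh_X\ge\E[\frac{Z-1}{Z+1}]\,\E\log Z$.

Section~\ref{sec:mixing} reduces mixing on $G$ to the growth of a Green distance on the GW tree. As in~\cite{BLPS,BLP}, we first bound an $L^2$ norm and then use the spectral gap. Those papers bound the norm by exposing a truncated tree with $n^{1-o(1)}$ vertices. We instead bound the probability that two short walks close a cycle, an estimate of the kind used in~\cite{BrS}, and this is insensitive to large degrees. To handle all starting points we run many walks in succession, as in~\cite{BS,BCS}. Section~\ref{sec:fluct} analyzes the Green distance and proves both theorems. Section~\ref{sec:entropy} proves Proposition~\ref{prop:entropy}.

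\section{Mixing from the worst starting point}\label{sec:mixing}

Write $L=\log N$. ``The walk'' is either SRW or the NBRW. Times are rounded down, and $d_\tv(t)=1$ for $t<0$. The letters $C,c$ denote positive constants. Error terms are uniform over starting points, trees and revealed sets.

\subsection{Lifting the walk to a tree}
Let $\cE$ be the set of half-edges and $\bar e$ the partner of $e$. We record the half-edges $E_0,E_1,\dots$ through which the walk leaves its successive positions. So $E_{t+1}$ is uniform among the half-edges at the vertex of $\bar E_t$, with $\bar E_t$ excluded for the NBRW. From now on $P$ is this doubly stochastic kernel and $\pi$ is uniform on $\cE$. For SRW this shifts $d_\tv$ by one step, which affects none of our statements.

The \emph{cone} $T_e$ is the tree of nonbacktracking paths in $G$ that begin with $e$. Its root is the path $(e)$, and the \emph{label} $e(u)$ of a vertex $u$ is the half-edge that begins its last step. The chain started at $e$ lifts to $T_e$ until it backtracks along $e$. A step from the parent of $u$ to $u$ projects to $e(u)$, and the reverse step projects to $\overline{e(u)}$.

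More generally, let $T$ be a tree with root $\rho$ in which each vertex $u$ has $Z_u\ge2$ children, and let $|u|$ be the depth of $u$. Give $\rho$ an extra parent, at which the walk $(X_t)$ is killed. We drive the walk by i.i.d.\ \emph{coins} $\eta_t=\pm1$, where $\P(\eta_t=1)$ is $\frac23$ for SRW and $1$ for the NBRW. On a coin $-1$, the walk at $u$ moves to the parent with probability $3/(Z_u+1)$. In all other cases it moves to a uniform child. With $S_t=\eta_1+\dots+\eta_t$,
\begin{equation}\label{eq:dom}
|X_j|-|X_i|\ge S_j-S_i\qquad(i\le j).
\end{equation}
Let $\kappa=\inf\{t:S_t=-1\}$. Then $\P(\kappa=\infty)\ge\frac12$ and $\P(t<\kappa<\infty)\le Ce^{-ct}$. By~\eqref{eq:dom}, each level is visited $O(1)$ times in expectation.

Let $\Q^T$ be the law of the walk conditioned on $\kappa=\infty$. We write $\Q^e$ when $T=T_e$, and $\Q$ for the average of $\Q^T$ over a GW tree with offspring $Z$. Conditioning instead on $\kappa>i$ changes the law by $O(e^{-ci})$, so
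\begin{equation}\label{eq:markov}
\big\|\Q^e(E_{i+j}\in\cdot)-\Q^e(E_i\in\cdot)P^j\big\|_\tv\le Ce^{-ci}\qquad(i,j\ge0).
\end{equation}

Call $i$ a \emph{regeneration time} if $S_j<S_i\le S_{j'}$ whenever $j<i<j'$. These times depend only on the coins. Under $\Q$ we list them as $0=\theta_0<\theta_1<\cdots$; by standard facts on biased walk on $\mathbb Z$, their gaps are i.i.d.\ with an exponential tail. By~\eqref{eq:dom}, at such a time the walk is deeper than ever before, and it stays in the subtree of its position forever. On a GW tree we have the following two properties.
\begin{itemize}
\item[(R1)] Given the coins, the visited vertices have i.i.d.\ offspring numbers in order of discovery, and the subtree of each of them is a GW tree.
\item[(R2)] Let $\theta$ be the first regeneration time at or after a stopping time. The subtree of $X_\theta$, with the later coins and steps, has law $\Q$. It is independent of the earlier steps and of the rest of the tree.
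\end{itemize}
For (R2), note that $\{\theta=i,\kappa=\infty\}$ is the intersection of $\{S_j\ge S_i\ \forall j>i\}$ with an event determined by the first $i$ steps, and these steps do not inspect the subtree of $X_i$.

Let $\gamma_u\ge\frac12$ be the probability that SRW from $u$ never visits the parent of $u$. Let $\cC_u$ be the sum of $\gamma_v$ over the children $v$ of $u$, so that $\gamma_u=\cC_u/(1+\cC_u)$. Define
\[
\omega_u=\begin{cases}\log(1+\cC_u)&\text{for SRW},\\ \log Z_u&\text{for the NBRW},\end{cases}
\qquad W(v)=\sum_{u\in[\rho,v]}\omega_u,\qquad W_t=W(X_t).
\]
In both cases
\begin{equation}\label{eq:omega}
\tfrac12\log Z_u\le\omega_u\le2\log Z_u .
\end{equation}
The function $W$ is a version of the Green distance; see~\cite{BHM} for its relation to entropy on groups.

\begin{lemma}\label{lem:green}
\textup{(a)} The expected number of steps from $v$ along a given edge is at most $e^{-W(v)}$, with equality for edges to children.

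\textup{(b)} $\sum_{|v|=j}Z_ve^{-W(v)}\le2$ for every $j$.

\textup{(c)} $\Q^T(\max_{i\le t}W_i>W_t+y)\le2te^{-y}$ for $y>0$.
\end{lemma}
\begin{proof}
This is immediate for the NBRW. For SRW, $1-\gamma_u=e^{-\omega_u}$, so the walk from $v$ hits an ancestor $u$ with probability $e^{W(u)-W(v)}$. A union bound over $i<t$ gives (c). Let $g(u,v)$ be the expected number of visits to $v$ from $u$, divided by the degree of $v$. This function is symmetric, and $g(\rho,\rho)=1/(1+\cC_\rho)$. Hence $g(\rho,v)=g(v,\rho)=e^{-W(v)}$, which is (a). The sum in (b) is the expected number of steps from level $j$ to level $j+1$, and each such step is the last with probability at least $\frac12$.
\end{proof}

The rest of this section proves the following reduction.

\begin{theorem}\label{thm:reduction}
Let $\tau\to\infty$ satisfy $r\le\tau=O(L)$, and let $s=\lceil\log^2\tau+r^{2/3}\rceil$. For every $\epsilon>0$ and every deterministic integer $0\le t=O(\tau)$, w.h.p.
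\begin{align}
d_\tv(r+t+4s)&\le\Q(W_t\le L)+\epsilon\qquad\text{provided } t\ge s,\label{eq:upper}\\
d_\tv(r+t-2s)&\ge\Q(W_t\le L-7\log L-\mu s)-\epsilon,\label{eq:lower}\\
d_\tv(r-2s)&\ge1-\epsilon.\label{eq:traponly}
\end{align}
\end{theorem}

Fix $\tau$ and $s$, and put $R=r+s$. We will use that
\[
s=o(\tau),\qquad s\gg\log\tau+\sqrt R,\qquad R=O(\log^2L).
\]

\subsection{Contraction}
For a measure $\nu$ on $\cE$, let $|\nu|$ be its total mass and $\|\nu\|_2^2=\sum_e\nu(e)^2$.

\begin{lemma}\label{lem:gap}
There are absolute constants $C$ and $\lambda<1$ such that w.h.p.\ $\|\nu P^t-|\nu|\pi\|_2\le C\lambda^t\|\nu\|_2$ for all $\nu$ and $t$.
\end{lemma}
\begin{proof}
Let $\Pi$ average a function on $\cE$ over the half-edges of each vertex, and let $\iota f(e)=f(\bar e)$. The norm $\lambda_0$ of $\Pi\iota\Pi$ on mean-zero functions is the largest modulus of a nontrivial eigenvalue of SRW. We first show that $\lambda_0\le1-c$ w.h.p.

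Splitting vertices enlarges the range of $\Pi$, so it can only increase $\lambda_0$. We may therefore assume that all degrees lie in $\{3,4,5\}$. By~\cite[Lemma~5.3]{BKW}, a configuration model on $n$ vertices with degrees between $3$ and $n^{0.02}$ w.h.p.\ has conductance bounded below by an absolute constant. Cheeger's inequality then gives a gap at $1$.

Suppose $f$ is an eigenfunction with eigenvalue at most $-1+\delta$ and with unit norm under the stationary law. For a uniform directed edge $(x,y)$,
\[
\E(|f(x)|-|f(y)|)^2\le\E(f(x)+f(y))^2\le2\delta .
\]
The gap at $1$ gives $\Var|f|=O(\delta)$, so $|f|\ge\frac12$ outside a set of stationary mass $O(\delta)$. Hence all but $O(\delta N)$ edges cross the cut given by the sign of $f$. A fixed cut has exactly $j$ noncrossing edges with probability at most
\[
\binom N{2j}\frac{(2j-1)!!\,(N/2-j)!}{(N-1)!!}\le\binom N{2j}(N+1)2^{j-N/2}.
\]
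There are at most $2^{N/3}$ cuts. So for a small absolute $\delta$, w.h.p.\ no such $f$ exists.

For SRW, $P^t=\iota(\Pi\iota\Pi)^{t-1}$ for $t\ge2$, and we are done. For the NBRW we bound $\|P^2\|$, as in~\cite{Anantharaman}. Here $P=\iota U$, where $U$ is symmetric, equals the identity on the range of $\Pi$, and has norm at most $\frac12$ on its orthogonal complement. Let $f$ be a mean-zero unit vector and $b=\|f-\Pi f\|$. Then
\[
\|P^2f\|^2\le\|Uf\|^2\le1-\tfrac34b^2,\qquad
\|P^2f\|^2\le\tfrac14+\tfrac34\|\Pi\iota Uf\|^2\le\tfrac14+\tfrac34(\lambda_0+\tfrac b2)^2 .
\]
Use the first bound if $b\ge1-\lambda_0$ and the second otherwise.
\end{proof}

\subsection{Leaving the slowest neighborhood}

\begin{lemma}\label{lem:speed}
Let $2\le k'_0\le k'_1\le\cdots$. Put $a_i=(k'_i+1)/(k'_i-1)$ for SRW and $a_i=1$ for the NBRW, and let $\phi(i)=\sum_{l<i}a_l$. Consider the walk on a tree with all $Z_u\ge2$, whose root may or may not have a parent. For each $t$ there is a variable $\xi\ge0$ with $\E\xi\le C\sqrt{t+1}$ such that, for all $j\le t$ before killing,
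\begin{align*}
\phi(|X_j|)&\ge j-\xi\quad\text{if }Z_{X_i}\ge k'_{|X_i|}\text{ for all }i<j,\\
\phi(|X_j|)&\le j+\xi\quad\text{if }Z_{X_i}\le k'_{|X_i|}\text{ for all }i<j.
\end{align*}
\end{lemma}
\begin{proof}
Only SRW needs an argument. The increments of $\phi(|X_j|)$ are bounded by $3$. At a vertex of depth $i\ge1$ with $z$ children, their conditional mean is
\[
\frac{z-1}{z+1}\,a_i-\frac{a_{i-1}-a_i}{z+1}.
\]
The first term is at least $1$ if $z\ge k_i'$, and at most $1$ if $z\le k'_i$. The sequence $(a_i)$ is nonincreasing in $[1,3]$, and each level is visited $O(1)$ times in expectation. So the second terms and the steps from the root contribute $O(1)$ in expectation. Doob's inequality bounds the martingale part.
\end{proof}

\begin{lemma}\label{lem:escape}
W.h.p.\ the following holds for every $x\in\cE$. There is an event $\Omega_x$, determined by the first $R$ steps of the chain from $x$, such that $\P_x(\Omega_x)=1-o(1)$ and
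\[
\P_x(E_i=f,\ \Omega_x)\le\frac1{L\tau^{13}}\qquad\text{for all }f\in\cE\text{ and }i\ge R .
\]
\end{lemma}
\begin{proof}
Since $P$ is doubly stochastic, it suffices to treat $i=R$. Call a vertex a \emph{hub} if its degree exceeds $L^{15}$. From a vertex $o$ that is not a hub, explore by breadth-first search the non-hubs that can be reached in at most $R$ steps through non-hubs, and reveal the partners of all their half-edges. This makes at most $K=L^{15(R+2)}$ pairings, and $\log K=O(\log^3L)$. As in~\cite[Lemma~2.1]{LS}, each pairing returns to a discovered non-hub with probability $N^{-1+o(1)}$. So with probability $1-N^{-2+o(1)}$, the explored non-hubs span at most one cycle.

Let $J'=\max\{j:m_j\le L/(2\log 2K)\}$, so that $J'\le J$. For $j\le J'$, the definition~\eqref{eq:trap} gives $q:=\P(Z<k_j)<N^{-1/m_j}$, while $2K\le N^{1/(2m_j)}$. The probability that at least $6m_j$ pairings land on vertices of degree at most $k_j$ is thus at most $(2Kq)^{6m_j}\le N^{-3}$. By a union bound, w.h.p.\ for all $o$ and all $j\le J'$, the explored non-hubs span at most one cycle, and at most $6m_j$ of them have degree at most $k_j$. Fix such a graph.

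Let $o$ be the vertex of $\bar x$, and lift the walk to the tree of nonbacktracking paths from $o$. Put $j_0=\lceil14\log_2\tau\rceil$ and
\[
k'_i=\begin{cases}2&i<j_0,\\ k_{\min(i-j_0,J')}&i\ge j_0,\end{cases}\qquad m'_i=k'_0\cdots k'_{i-1}.
\]
Call a vertex $u$ of this tree \emph{thin} if it is not a hub and $Z_u<k'_{|u|}$. Stop the walk when it arrives at a hub or a thin vertex.

For the stopped SRW started at depth $l\ge1$, the process $(k'_l)^{-|X_t|}$ is a supermartingale until it reaches depth $l-1$. So it gets there with probability at most $1/k'_l$. By symmetry of the Green function, as in Lemma~\ref{lem:green}, we obtain the following bound, which is immediate for the NBRW:
\begin{equation}\label{eq:stopped}
\E\big[\text{number of steps along a given edge out of }u\big]\le 2/m'_{|u|+1}.
\end{equation}
In a graph with at most one cycle, there are at most two nonbacktracking paths with given endpoints and length. Hence, for $j_0\le i\le R$ and $j=\min(i-j_0,J')$, the stopped walk can reach at most $12m_j$ thin vertices of depth $i$. Also $m'_i\ge2^{j_0}m_j$. By~\eqref{eq:stopped}, it stops at a thin vertex by time $R$ with probability at most $24(R+1)2^{-j_0}=o(1)$.

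Let $b\ge0$ be minimal with $m_{J'+1}k_{J'}^b\ge L$, and let $i_\star=j_0+J'+1+b$. Then $m'_{i_\star}\ge L\tau^{14}$. Since $k_{J'}^{J'+1}\ge m_{J'+1}>L/(2\log2K)\ge\sqrt L$, we have
\[
b\le1+\frac{\log(2\log2K)}{\log k_{J'}}\le1+C\,\frac{(J+1)\log\log L}{\log L}=O(\log\tau).
\]
The last step is clear if $J+1\le\sqrt{\log L}$; otherwise use $\log\log L\le2\log(J+1)$ and $J\le\min(\tau,\log_2L)$. Therefore $\phi(i_\star)\le r+O(\log\tau)$, with $\phi$ as in Lemma~\ref{lem:speed}.

Let $\Omega_x$ be the event that the walk is either stopped at a hub by time $R-1$, or is unstopped and at depth at least $i_\star$ at time $R-1$. Lemma~\ref{lem:speed} and $s\gg\log\tau+\sqrt R$ give $\P_x(\Omega_x)=1-o(1)$. On leaving a hub, the chain takes any given value with probability at most $L^{-15}$, and this bound persists at later times. So the first alternative contributes at most $L^{-15}$ to $\P_x(E_R=f,\Omega_x)$. By~\eqref{eq:stopped}, the second contributes at most $\sum_{i\ge i_\star}4/m'_{i+1}\le4/(L\tau^{14})$.
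\end{proof}

\subsection{Probing a cone}
A \emph{probe of size $\ell$} explores a rooted forest by at most $\ell$ requests. Each request is for a root, or for a uniform child of a vertex already reached. The probe learns the number of children of the requested vertex, and which earlier request, if any, returned the same vertex. It chooses its next request from these data and external randomness. When we probe a cone, we reveal the matching only as needed: reaching $u$ reveals the partner of $e(u)$.

\begin{lemma}\label{lem:probe}
Condition on the partners of a set $A=\bar A\subset\cE$. Let $B\subset\cE\setminus A$ be nonempty, and run a probe of size $\ell$ on the cones $(T_e)_{e\in B}$, where $|A|+|B|+\ell\le N^{1/3}$. Say that the probe \emph{touches} $A$ when it requests a vertex with label in $A$.

\textup{(a)} There is a coupling under which, with probability $1-O(\ell^4(|A|+|B|)/N)$, the probe does not touch $A$ and sees the same data as on independent GW trees.

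\textup{(b)} Let $|B|=1$. The probability that, before touching $A$, the probe reaches two distinct vertices whose labels lie on the same edge of $G$ is $O(\ell^4/N)$.
\end{lemma}
\begin{proof}
When $u$ is first reached, draw in advance $\ell$ independent uniform children of $u$, to serve later requests. Let $\cR_u$ consist of their labels and of $\overline{e(u)}$. An \emph{overlap} occurs if $\cR_u$ meets $B$ or an earlier $\cR_{u'}$.

Until there is an overlap or a touch, the label of each newly reached $u$ is unrevealed. So $\overline{e(u)}$ is uniform over all but at most $|A|+2\ell$ half-edges, and the conditional law of $Z_u$ is within $(|A|+2\ell)/N$ of that of $Z$. Moreover, each of the $\ell+1$ draws that form $\cR_u$ takes any given value with probability at most $2/N$. This is because moving to a uniform other half-edge of the same vertex is a doubly stochastic operation.

Thus an overlap precedes any touch with probability $O(\ell^2(|B|+\ell^2)/N)$. Also, some $\cR_u$ meets $A$ before an overlap with probability $O(\ell^2|A|/N)$. This proves (a). The event in (b) forces an overlap before any touch.
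\end{proof}

The weight $W_t$ depends on the entire tree, but a small probe can estimate it.

\begin{lemma}\label{lem:estimate}
For $t=O(\tau)$ there is a probe of size $O(\tau^8)$ that runs the $\Q^T$-walk for $t$ steps and returns a number $\widehat W$ with $\P(|\widehat W-W_t|>1)=o(1)$, uniformly in $T$.
\end{lemma}
\begin{proof}
For the NBRW the probe sees $W_t$ exactly. For SRW, $\cC_u/Z_u\in[\frac12,1]$ is the probability that SRW from a uniform child of $u$ never visits $u$. For each $u\in[\rho,X_t]$, estimate it from $\lceil\tau^6\rceil$ independent walks of length $\tau$. By~\eqref{eq:dom} the bias is $O(e^{-c\tau})$. By Chebyshev's inequality, the sampling error exceeds $\tau^{-2}$ with probability at most $\tau^{-2}$. So with probability $1-O(1/\tau)$, all of the $O(\tau)$ terms $\omega_u$ are estimated to within $O(\tau^{-2})$.
\end{proof}

Both bounds in Theorem~\ref{thm:reduction} use $M=\lceil L\tau\rceil$ successive rounds of exploration. Let $\cF_i$ record the revealed pairs and the auxiliary randomness of the first $i$ rounds. Given $\cF_i$, the rest of the matching is uniform. Round $i$ produces a score $\Xi_i\ge0$. Suppose that a constant $0<p\le2$ and a function $\Psi\ge0$ of $G$ satisfy
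\[
\E[\Xi_i\mid\cF_{i-1}]\le p,\qquad\E[\Xi_i\mid G,\cF_{i-1}]\ge\Psi\qquad(i\le M).
\]
Then $\E\Psi^M\le\E\prod_i\Xi_i\le p^M$. Hence, for fixed $\epsilon>0$,
\begin{equation}\label{eq:rounds}
\P(\Psi>p+\epsilon)\le(1+\epsilon/2)^{-M}=o(1/N).
\end{equation}

\subsection{The upper bound}
\begin{proof}[Proof of~\eqref{eq:upper}]
Fix $x\in\cE$, and let $\cG$ be the event that $G$ satisfies Lemmas~\ref{lem:gap} and~\ref{lem:escape}. Each round will reveal $O(\tau^8)$ edges, so at most $L\tau^{11}$ half-edges are ever revealed. A round has two steps.

\emph{Step 1: finding a fresh cone.} Run the chain from $x$, revealing partners as needed. Call a time $i$ \emph{new} if the partner of $E_i$ has not been revealed before, in this round or an earlier one. At the first new time $i\ge R$, toss a fresh sequence of coins to drive the walk on $T_{E_i}$. If $\kappa=\infty$ for these coins, set $\beta=i$ and stop, without revealing $\bar E_i$. Otherwise follow the walk for $\kappa$ steps, continue to the next new time, and repeat. If $\beta>R+s$, abandon the round at time $R+s$ and set $\Xi=0$.

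Given $G$ and the history up to time $\beta$, the continuation of the chain has law $\Q^{E_\beta}$. We claim that on $\cG$,
\begin{equation}\label{eq:beta}
\P(\beta>R+s\mid G,\text{ earlier rounds})=o(1).
\end{equation}
By Lemma~\ref{lem:escape}, with probability $1-o(1)$ no $E_i$ with $R\le i\le R+s$ was revealed in an earlier round. Let $b=\lceil C\log\tau\rceil$ with $C$ large. By Lemma~\ref{lem:gap}, all entries of $P^b$ are at most $\tau^{-3}$. So with probability $1-O(1/\tau)$ we have $E_{i+b}\notin\{E_j,\bar E_j:j<i\}$ for all $i\le R+s$. On these two events, every interval $[i,i+b]\subset[R,R+s]$ contains a new time. Each attempt succeeds with probability at least $\frac12$, and a failed attempt has a duration with an exponential tail. Since $s\gg b$, \eqref{eq:beta} follows.

Put $\delta_e=\sup_{t'>t+s}\|\Q^e(E_{t'}\in\cdot)-\pi\|_\tv$. By convexity and~\eqref{eq:beta}, on $\cG$,
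\begin{equation}\label{eq:convex}
d_\tv^{(x)}(r+t+4s)\le\E\big[\delta_{E_\beta}\ind_{\{\beta\le R+s\}}\mid G,\text{ earlier rounds}\big]+o(1).
\end{equation}

\emph{Step 2: probing it.} Let $e=E_\beta$, and let $A$ be the set of half-edges revealed so far, so that $e\notin A$. Run two independent $\Q^e$-walks for $t+1$ steps. Then compute the estimate $\widehat W$ of Lemma~\ref{lem:estimate} for the first walk at time $t$. Say that there is a \emph{clash} if neither walk touches $A$, and together they reach two distinct vertices of $T_e$ whose labels lie on the same edge of $G$. Set
\[
\Xi=\ind\{\widehat W\le L-1\}+\ind\{\text{the probe touches }A\}+\lambda^{s/2}N\,\ind\{\text{clash}\}.
\]
Since $\lambda^{s/2}$ decays faster than any power of $\tau$, Lemmas~\ref{lem:probe} and~\ref{lem:estimate} give
\begin{equation}\label{eq:annealed}
\E[\Xi\mid\text{earlier rounds}]\le\Q(W_t\le L)+o(1).
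\end{equation}

Now condition on $G\in\cG$ and on everything before Step 2. Define
\[
\nu(f)=\Q^e\big(E_{t+1}=f,\ W_t>L-2,\ \text{the first $t+1$ steps do not touch }A\big).
\]
Then $\|\nu\|_2^2$ is the probability that both walks satisfy these constraints and have the same $E_{t+1}$. If their last steps are different directed edges of $T_e$, there is a clash. By Lemma~\ref{lem:green}(a), the probability that the last steps are the same directed edge is at most $2e^{2-L}$. Hence
\[
N\|\nu\|_2^2\le 2e^2+N\,\P(\text{clash}).
\]
Using~\eqref{eq:markov} with $i=t+1>s$, then Lemma~\ref{lem:gap} and the Cauchy--Schwarz inequality,
\[
\delta_e\le1-|\nu|+C\lambda^s\sqrt N\|\nu\|_2+o(1)
\le1-|\nu|+\lambda^{s/2}N\,\P(\text{clash})+o(1).
\]
By Lemma~\ref{lem:estimate}, the right side is at most the conditional mean of $\Xi$, plus $o(1)$.

Together with~\eqref{eq:convex} and~\eqref{eq:annealed}, this shows that~\eqref{eq:rounds} applies with
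\[
\Psi=\ind_\cG\,\big(d^{(x)}_\tv(r+t+4s)-\epsilon\big)_+,\qquad p=\Q(W_t\le L)+\epsilon .
\]
A union bound over $x$ gives~\eqref{eq:upper} with $3\epsilon$ in place of $\epsilon$.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of~\eqref{eq:lower} and~\eqref{eq:traponly}]
Let $t'=r+t-s$. We may assume $t'\ge s$, as otherwise there is nothing to prove. Fix $G$ and $e$. Consider the directed edges of $T_e$ that leave vertices $v$ with $|v|\le t'$ and $W(v)\le L-2\log L$. By Lemma~\ref{lem:green}(b), there are $O(t'N/L^2)=o(N)$ of them, so their projections form a set of $\pi$-measure $o(1)$. By~\eqref{eq:markov} with $i=s$,
\begin{equation}\label{eq:quenchedlower}
d_\tv(t'-s)\ge\Q^e(W_{t'}\le L-2\log L)-o(1)\qquad\text{for every }e.
\end{equation}

Let $j_0=\lceil\log_2(10J+10)\rceil$ and $I=(J-j_0)_+$. Call $e$ a \emph{trap} if $Z_u\le k_{|u|+j_0}$ for all $u\in T_e$ with $|u|<I$. Level $i\le I$ of a trap has at most $m_{i+j_0}/m_{j_0}$ vertices. So there are at most $L$ vertices on level $I$, and at most $L$ above it. If $I=0$, every half-edge is a trap.

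In a \emph{trial}, take an unrevealed $e$ and reveal the first $I$ levels of $T_e$ breadth first. Give up as soon as a vertex violates the trap condition or projects to a vertex of $G$ that was met before. A round makes up to $N^{1/4}$ trials, stopping at the first success. If there is none, set $\Xi=1$. Otherwise apply Lemma~\ref{lem:estimate} at time $t'$ in the cone just found, and set $\Xi=\ind\{\widehat W>L-2\log L-1\}$. All rounds together reveal $o(N^{1/3})$ half-edges.

For $j_0\le j<J$ we have $k_j\le L$ and $\P(Z\le k_j)\ge N^{-1/m_j}\ge N^{-1/10}$. The vertices of degree at most $L+1$ met earlier carry at most $N^{1/2}$ half-edges. So each pairing at level $j-j_0$ is acceptable with conditional probability at least $(1-N^{-2/5})N^{-1/m_j}$. A trial therefore succeeds with probability at least
\[
(1-N^{-2/5})^{L}\,N^{-I/m_{j_0}}\ge\tfrac12N^{-1/10},
\]
and a round finds a trap with probability $1-o(1)$. The labels on level $I$ of this trap are distinct and unrevealed. By Lemma~\ref{lem:probe}(a), up to an error $o(1)$ we may replace their cones by independent GW trees. Let $\Q'$ be the resulting law of the conditioned walk.

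Let $t_I$ be the hitting time of level $I$. Apply Lemma~\ref{lem:speed} with $k'_i=k_{i+j_0}$. Since $\phi(I)\ge r-3j_0$, we have $t_I>r-s$ with $\Q'$-probability $1-o(1)$. By~\eqref{eq:omega}, $W\le2\log m_J\le2\log L$ above level $I$.

Suppose $t_I\le t'$, and let $\theta$ be the first regeneration time at or after $t_I$. With probability $1-o(1)$ we have $\theta-t_I=O(\log\tau)$. By (R1), \eqref{eq:omega} and Markov's inequality, the vertices of depth at least $I$ visited before $\theta$ then have total weight at most $\mu s$, with probability $1-o(1)$. By (R2), the weight process $W'$ of the walk after $\theta$ has law $\Q$. Using Lemma~\ref{lem:green}(c), we conclude that whether or not $t_I\le t'$, with probability $1-o(1)$,
\[
W_{t'}\le2\log L+\mu s+\max_{i\le t}W'_i\le4\log L+\mu s+W'_t .
\]
Hence $\E[\Xi\mid\text{earlier rounds}]\le\Q(W_t>L-7\log L-\mu s)+o(1)$. On the other hand, \eqref{eq:quenchedlower} gives $\E[\Xi\mid G,\text{ earlier rounds}]\ge1-d_\tv(t'-s)-o(1)$. Now~\eqref{eq:rounds} yields~\eqref{eq:lower}.

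If $t=0$, then $t_I>t'$ with probability $1-o(1)$. In that case the annealed mean of $\Xi$ is $o(1)$, which gives~\eqref{eq:traponly}.
\end{proof}

\section{Entropy fluctuations on Galton--Watson trees}\label{sec:fluct}

In this section we study $W_t$ under $\Q$ and deduce the main theorems. For harmonic measure and $\E Z<\infty$, tightness on the scale $\sqrt t$ was proved in~\cite[Proposition~3]{BLPS}, also by regeneration. We need bounds that are uniform in $Z$, and a limit law.

\begin{proposition}\label{prop:fluct}
Let $Z\ge2$ and $\mu<\infty$. Then $\bh\asymp\mu$, with absolute constants, and the following hold under $\Q$.

\textup{(a)} $W_t/t\to\bh$ in probability, $\E W_t\le2(t+1)\mu$, and $\E(W_t-\bh t)^2\le C(t+1)\mu_2$ for an absolute $C$.

\textup{(b)} If $\mu_2<\infty$, then $(W_t-\bh t)/\sqrt t$ converges in law to $\mathcal N(0,\sigma^2)$. Here $\sigma>0$ for SRW, and $\sigma^2=\Var(\log Z)$ for the NBRW.

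\textup{(c)} If $\mu_2=\infty$, then $\Q(W_{t'}\le y')-\Q(W_t\le y)\to0$ whenever $t\to\infty$ and $|t'-t|+|y'-y|=O(\sqrt t)$.
\end{proposition}
\begin{proof}
The bound on $\E W_t$ follows from (R1) and~\eqref{eq:omega}. Let $x_i=X_{\theta_i}$ and $\Delta_i=\theta_{i+1}-\theta_i$. Block $B_i$ consists of the subtree of $x_i$ with the descendants of $x_{i+1}$ removed, together with the walk from time $\theta_i$ to $\theta_{i+1}$. By (R2) the blocks are i.i.d., and we extend them to all $i\in\mathbb Z$.

Let $U_i=\sum_{u\in[x_i,x_{i+1})}\omega_u$. Let $V_i$ be the sum of $2\log Z_u$ over the vertices visited during $[\theta_i,\theta_{i+1})$. Then $\frac12\log Z_{x_i}\le U_i\le V_i$. Given the coins, $V_i$ is dominated by a sum of $\Delta_i$ independent copies of $2\log Z$. So $h:=\E U_0/\E\Delta_0\asymp\mu$, and $\zeta_i:=U_i-h\Delta_i$ has mean zero and $\E\zeta_i^2\le C\mu_2$. We prove (a)--(c) with $h$ in place of $\bh$, and then identify the two. If $K$ is defined by $\theta_K\le t<\theta_{K+1}$, then
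\begin{equation}\label{eq:blocks}
\Big|W_t-ht-\sum_{0\le i<K}\zeta_i\Big|\le V_K+h\Delta_K .
\end{equation}

We use Gordin's martingale approximation~\cite{Gordin}. For SRW, $\cC_u\ge1$. So $\gamma_u$ and $\omega_u$ are Lipschitz functions of $\gamma_v$ for each child $v$ of $u$, with constants $\frac14$ and $\frac12$ respectively. Since $\gamma\in[\frac12,1]$, changing the blocks $(B_j)_{j>i+l}$ changes $\zeta_i$ by at most $4^{-l}$, for every $l\ge0$. For the NBRW it does not change $\zeta_i$ at all. With $\mathcal B_i$ the $\sigma$-field generated by $(B_j)_{j\ge i}$, it follows that
\[
\psi_i=\sum_{j<i}\E[\zeta_j\mid\mathcal B_i]\qquad\text{satisfies}\qquad|\psi_i|\le2 .
\]
The variables $M_i=\zeta_i+\psi_i-\psi_{i+1}$ are stationary and ergodic. Each $M_i$ is $\mathcal B_i$-measurable, and $\E[M_i\mid\mathcal B_{i+1}]=0$. The partial sums of $(\zeta_i)$ and $(M_i)$ differ by at most $4$. Since $K\le t$, Doob's inequality in reverse time bounds the second moment of the sum in~\eqref{eq:blocks} by $C(t+1)\mu_2$. The right side of~\eqref{eq:blocks} obeys the same bound, as we see by summing over the values of $K$. This proves the second moment bound in (a).

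Now fix the law of $Z$. By renewal theory, $\Delta_K$ is tight and $K=t/\E\Delta_0+O_\P(\sqrt t)$. So the right side of~\eqref{eq:blocks} is tight, and the ergodic theorem gives
\begin{equation}\label{eq:repr}
W_t=ht+\sum_{0\le i<t/\E\Delta_0}\zeta_i+o_\P(\sqrt t).
\end{equation}
In particular $W_t/t\to h$. If $\mu_2<\infty$, the central limit theorem for stationary ergodic martingale differences~\cite{Billingsley} gives (b), with $\sigma^2=\E M_0^2/\E\Delta_0$. If $\sigma=0$, then $|\zeta_0|\le4$ almost surely. This is impossible for SRW. Indeed, for every $l$, with positive probability the walk goes back and forth $l$ times along one edge, takes two steps down and regenerates, while seeing only one fixed offspring number $k$. Then $\zeta_0\le4\log k-h(2l+2)$.

For (c), let $\zeta'_i$ be $\zeta_i$ computed with $\gamma_{x_{i+1}}$ replaced by $1$. These variables are i.i.d.\ with infinite variance, and $|\zeta_i-\zeta_i'|\le1$. The same martingale approximation shows that $\sum_{i<k}(\zeta_i-\zeta'_i)$ has variance $O(k)$. Esseen's inequality~\cite{Esseen} states that
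\[
\sup_y\P\Big(\Big|\sum_{0\le i<k}\zeta'_i-y\Big|\le\ell\Big)\le C\ell\,\big(k\,\E[\min(|\zeta'_0-\zeta'_1|,\ell)^2]\big)^{-1/2},
\]
and the right side tends to $0$ for $\ell\asymp\sqrt k$. By~\eqref{eq:repr}, $W_t$ lies in any given interval of length $O(\sqrt t)$ with probability $o(1)$. Also by~\eqref{eq:repr}, $W_{t'}-W_t=O_\P(\sqrt t)$. This proves (c).

It remains to show that $h=\bh$, which is clear for the NBRW. Run SRW on the augmented tree, driven by the coins away from the root, and let $H_t$ be the mean entropy in~\eqref{eq:h}. After the first regeneration time the walk has law $\Q$, so $W_t/t\to h$ in probability. By (R1) and~\eqref{eq:omega}, $W_t/t$ is uniformly integrable, so $\E W_t/t\to h$. The Green function at the root is now $1/\cC_\rho\le2/(1+\cC_\rho)$, which gives $\P_\rho(X_t=v\mid T)\le2\deg(v)e^{-W(v)}$. By Lemma~\ref{lem:green}(b), $\sum_{|v|\le t}e^{-W(v)}\le t+1$. The first bound, and Gibbs' inequality applied with the second, give
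\[
\E W_t-\E\log(2\deg X_t)\le H_t\le\E W_t+\log(t+1).
\]
Finally $\E\log\deg X_t=o(t)$, since $\log\deg X_t$ is at most the maximum of $t+1$ i.i.d.\ integrable variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $\log2\le\log Z\le L$ and $\bh\asymp\mu$, we have
\[
c\le t_\star\le CL,\qquad w\asymp\sqrt{t_\star\mu_2}/\bh,\qquad c\sqrt{t_\star}\le w\le Ct_\star,\qquad\log L\le C\bh w .
\]
Suppose that $\tau:=t_\star+r\to\infty$. Then $s=O(w+r^{2/3})$. Let $t_\pm=t_\star\pm\Gamma(w+s)$ for a large constant $\Gamma$. For $0\le t\le t_+$, Proposition~\ref{prop:fluct}(a) bounds the $L^2$ norm of $W_t/\bh-t$ by
\[
Cw\sqrt{(t+1)/t_\star}\le C\sqrt\Gamma\,(w+s).
\]
By Chebyshev's inequality, $\Q(W_{t_+}\le L)\le C/\Gamma$. Likewise, if $t_-\ge0$, then $\Q(W_{t_-}>L-7\log L-\mu s)\le C/\Gamma$. So~\eqref{eq:location} follows from~\eqref{eq:upper} and~\eqref{eq:lower}, with~\eqref{eq:traponly} replacing~\eqref{eq:lower} when $t_-<0$. If $t_\star+r$ is bounded, the same upper bound gives $\tmix(\epsilon)=O(\log^2\tau)$ w.h.p.\ for every $\tau\to\infty$ with $\tau=O(L)$. This is tightness.

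Return to $\tau=t_\star+r\to\infty$. We have
\[
\frac w\tau\asymp\Big(\frac{\mu_2}{\mu L}\Big)^{1/2}\frac{t_\star}{t_\star+J},
\]
and both factors are at most $1$. Thus~\eqref{eq:criterion} is equivalent to $w=o(\tau)$, and it implies cutoff at $\tau$. The comparison of the cutoff times follows from $r_Y\le r_X$ and Proposition~\ref{prop:entropy}.

Next, $\tmix(\epsilon)=O(\tau)$ by~\eqref{eq:location}, and $\tmix(\epsilon)\sim\tau$ if $t_\star=o(\tau)$. Passing to subsequences, assume instead that $t_\star\ge a\tau$ for a constant $a>0$. Then $s=o(t_\star)$ and $\mu s=o(L)$. By Markov's inequality and~\eqref{eq:lower}, there is $b=b(\epsilon)>0$ such that w.h.p.
\begin{equation}\label{eq:order}
\tmix(\epsilon)\ge r+bt_\star-2s .
\end{equation}
This proves $\tmix(\epsilon)\asymp\tau$.

Finally, suppose that~\eqref{eq:criterion} fails. Along a subsequence, $t_\star\ge a\tau$ and $\mu_2\ge a\mu L$ for some $a>0$. Since $\mu_2\le\frac12aL\mu+L^2\,\P(\log Z>aL/2)$, we get
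\[
\P(\log Z>aL/2)\ge\frac{a\mu}{2L}\ge\frac c{t_\star}.
\]
Let $b=b(\frac12)$ and $t=bt_\star/2$. With probability $1-o(1)$, at least $ct_\star$ blocks are complete by time $t$. The variables $Z_{x_i}$ are i.i.d.\ copies of $Z$, and $t_\star\to\infty$. So with probability at least some $\delta>0$, more than $4/a$ of these blocks have $\log Z_{x_i}>aL/2$. Then $W_t>L$ by~\eqref{eq:omega}. By~\eqref{eq:upper}, w.h.p.\ $\tmix(1-\delta/2)\le r+bt_\star/2+4s$. Together with~\eqref{eq:order} for $\epsilon=\frac12$, this rules out cutoff.
\end{proof}

For i.i.d.\ degrees we must replace the empirical offspring law by its limit.

\begin{lemma}\label{lem:continuity}
Let $Z,Z'\ge2$ have laws at total-variation distance $\delta$. The corresponding weights can be coupled so that $\P(|W_t-W'_t|>1)\le3(t+1)\delta$.
\end{lemma}
\begin{proof}
Build both trees from i.i.d.\ optimally coupled pairs $(Z_u,Z'_u)$. Let the walks agree until they visit a vertex with $Z_u\ne Z'_u$. This happens by time $t$ with probability at most $(t+1)\delta$, which settles the case of the NBRW.

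For SRW, let $D_u=|\gamma_u-\gamma'_u|\le\frac12$, and let $\bar D_u$ be the average of $D_v$ over the children of $u$. If $Z_u=Z'_u$, then $\cC_u,\cC_u'\ge Z_u/2$ gives $D_u\le\frac12\bar D_u$ and $|\omega_u-\omega'_u|\le2\bar D_u$. Hence $\E D_u\le\frac12\delta+\frac12\E D_u$, and so $\E[|\omega_u-\omega'_u|;Z_u=Z'_u]\le2\delta$. As in (R1), this bound applies to each of the first $t+1$ discovered vertices. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Let $n_k$ be the number of vertices of degree $k$. Before conditioning on parity,
\[
\E\sum_kk\,|n_k/n-p_k|\le\sum_{k\le n^{1/5}}\frac k{\sqrt n}+2\sum_{k>n^{1/5}}kp_k=o(1/\log n).
\]
The parity event has probability bounded below whenever it is possible. So w.h.p.\ $N\asymp n$, and the empirical offspring law is within $o(1/\log n)$ of that of $Z$ in total variation. By the law of large numbers, the empirical value of $\mu$ is w.h.p.\ bounded. Condition on such a degree sequence.

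Apply Theorem~\ref{thm:reduction} with $\tau=L$, and then Lemma~\ref{lem:continuity}. Let $\Q$ now refer to the limiting law, and put $\delta_n=(\log n)^{1/3}$. For every $t\asymp\log n$ and $\epsilon>0$, w.h.p.
\begin{align*}
d_\tv(t+\delta_n)&\le\Q(W_t\le\log n+\delta_n)+\epsilon,\\
d_\tv(t-\delta_n)&\ge\Q(W_t\le\log n-\delta_n)-\epsilon .
\end{align*}
Cutoff at $\bh^{-1}\log n$ follows from Proposition~\ref{prop:fluct}(a), and $\bh_X<\bh_Y$ from Proposition~\ref{prop:entropy}. If $\mu_2<\infty$, the window and the profile follow from Proposition~\ref{prop:fluct}(b).

Suppose that $\mu_2=\infty$. As $t$ runs from $\frac12\bh^{-1}\log n$ to $2\bh^{-1}\log n$, the quantity $\Q(W_t\le\log n)$ goes from $1-o(1)$ to $o(1)$. By Proposition~\ref{prop:fluct}(c) it does so in steps of size $o(1)$, so it tends to $\frac12$ along some sequence $t_n$. By (c) again, $d_\tv(t_n\pm\Gamma\sqrt{\log n})\to\frac12$ in probability for every $\Gamma$. So the window is not $O(\sqrt{\log n})$.
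\end{proof}

\section{Entropy comparison of the two walks}\label{sec:entropy}

We now prove Proposition~\ref{prop:entropy}. Let $(X_t)$ be SRW on the augmented tree $(T,\rho)$, and let $D=Z+1$ be the degree of $\rho$. The walk is transient, and the tree seen from the walker is stationary and reversible~\cite{LPP}. In particular, the mean entropy $H_t$ is subadditive and the limit in~\eqref{eq:h} exists.

Let $q(v)$ be the probability that the NBRW from $\rho$ visits $v$. Then $\sum_{|v|\le t}q(v)=t+1$, so Gibbs' inequality gives
\begin{equation}\label{eq:gibbs}
H_t\le\log(t+1)+\E\log D+\E\sum_{u\in(\rho,X_t)}\log(\deg u-1).
\end{equation}
The sum runs over the interior vertices of the geodesic from $\rho$ to $X_t$. These vertices are all visited by the walk, so stationarity already gives $\bh_X\le\bh_Y$. To improve this, we compute how often a visit contributes to the sum.

Let $\gamma_j\in(0,1)$ be the probability that SRW from the $j$th neighbor of $\rho$ never visits $\rho$. These variables are i.i.d.\ and independent of $D$. Put
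\[
\Sigma=\sum_{j\le D}\gamma_j,\qquad\Theta=\frac1D\sum_{j\le D}\gamma_j\Big(1-\frac{\gamma_j}\Sigma\Big).
\]
We claim that for every $f\ge0$ with $\E f(D)<\infty$,
\begin{equation}\label{eq:density}
\frac1t\,\E\sum_{u\in(\rho,X_t)}f(\deg u)\longrightarrow\E[f(D)\Theta].
\end{equation}
Index each $u$ in the sum by the time $i<t$ of its last visit. A time $i$ arises in this way exactly when the walk avoids $X_i$ during $(i,t]$, and $X_0$ lies in a branch at $X_i$ other than that of $X_{i+1}$. Seen from time $i$, the past and the future are conditionally independent walks from the root of an augmented tree. Let $i\to\infty$ and $t-i\to\infty$. The future enters branch $j$ and never returns with limiting probability $\gamma_j/D$. The past ends in another branch with limiting probability $1-\gamma_j/\Sigma$. Dominated convergence gives~\eqref{eq:density}.

Take $f=1$ in~\eqref{eq:density}. Away from $\rho$, the depth of the walk has drift $1-2/\deg X_i$, so stationarity gives $\E\Theta=\E[1-2/D]$. Now write $\E[\Theta\mid D=k]=1-F(k)/k$, where
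\[
F(k)=\E\bigg[\sum_{j\le k}(1-\gamma_j)+\frac{\sum_{j\le k}\gamma_j^2}{\sum_{j\le k}\gamma_j}\bigg].
\]
The identity for $\E\Theta$ reads $\E[(2-F(D))/D]=0$.

The function $F$ is strictly increasing. To see this, let $a=\sum_{j\le k}\gamma_j$ and $b=\sum_{j\le k}\gamma_j^2\le a$. Adding one more term $\gamma$ changes the expression in brackets by
\[
1-\gamma+\frac{\gamma(\gamma-b/a)}{a+\gamma}\ge(1-\gamma)\Big(1-\frac\gamma{a+\gamma}\Big)>0 .
\]
By~\eqref{eq:gibbs} and~\eqref{eq:density} with $f(k)=\log(k-1)$,
\[
\bh_X\le\E[\Theta\log Z]=\E\Big[\frac{Z-1}{Z+1}\log Z\Big]+\E\Big[\frac{2-F(D)}D\log(D-1)\Big].
\]
Suppose that $Z$ is not constant. Then $2-F(D)$ takes both signs. Let $k_\ast$ be the largest $k$ with $F(k)<2$. The last expectation equals
\[
\E\Big[\frac{2-F(D)}D\,\log\frac{D-1}{k_\ast-1}\Big].
\]
The integrand is nonpositive, and it is negative when $F(D)>2$. This proves the strict inequality. If $Z=k$ is constant, the walk has speed $\frac{k-1}{k+1}$ and is uniform on each level given its depth. Hence $\bh_X=\frac{k-1}{k+1}\log k$.
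\qed

\end{document}
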